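\documentclass[12pt]{article}
\usepackage[numbers,sort&compress]{natbib}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\def\T{\textup{T}}
\def\Tr{\textup{Tr}}
\def\Nm{\textup{Nm}}
\def\SO{\textup{SO}}
\def\diag{\textup{diag}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cO{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Integer symmetric matrices with only one extra eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $s(n)$ be the least integer such that every totally real algebraic integer of degree $n$ is an eigenvalue of an integer symmetric matrix of order at most $s(n)$. Bass, Estes and Guralnick asked whether $s(n)$ is bounded linearly in $n$, and Kummer [J. Algebra, 466 (2016): 195--203] showed that $s(n)\le 9n$. In this paper, we prove that $s(n)=n+1$ for every $n\ge 2$. More generally, for every monic polynomial $f\in\Z[x]$ with only real roots, there is an integer $a$ such that $(x-a)f(x)$ is the characteristic polynomial of a symmetric matrix with positive integer entries. We first construct a self-adjoint operator of this kind on some unimodular lattice, and then transport it to $\Z^{n+1}$ along explicit curves of rational orthogonal matrices. The same argument shows that every odd positive definite unimodular lattice of rank $n+1$ has a hyperplane section which is an ideal lattice of any prescribed totally real field of degree $n\ge2$.
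\end{abstract}

\section{Introduction}
An algebraic integer is \emph{totally real} if all of its conjugates are real. The eigenvalues of an integer symmetric matrix, and in particular those of a graph, are totally real algebraic integers. Hoffman \cite{hoffman} raised the converse problem, which was solved by Estes; see \cite{beg,salez} for other proofs.

\begin{theorem}\cite{estes}
Every totally real algebraic integer is an eigenvalue of an integer symmetric matrix.
\end{theorem}

We are interested in how large the matrix has to be. For a totally real algebraic integer $\theta$, let $s(\theta)$ be the least order of an integer symmetric matrix with eigenvalue $\theta$, and let $s(n)$ be the supremum of $s(\theta)$ over all such $\theta$ of degree $n$. Clearly $s(n)\ge n$. Bass, Estes and Guralnick \cite{beg} obtained an upper bound which is quadratic in $n$, and asked whether a linear bound holds. Kummer answered this question. To our knowledge, his bound is the best one available for general $\theta$.

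\begin{theorem}\cite{kummer}
$s(n)\le 9n$ for every $n$.
\end{theorem}

If rational entries are allowed, much smaller matrices suffice. Bender \cite{bender} proved that a monic real-rooted polynomial in $\Q[x]$ with a factor of odd degree is the characteristic polynomial of a rational symmetric matrix, so that order $n+1$ is always enough. Integrality, however, is a serious restriction. Estes and Guralnick \cite{eg} conjectured that every monic separable real-rooted $f\in\Z[x]$ is the minimal polynomial of an integer symmetric matrix. This was disproved by Dobrowolski \cite{dobrowolski}, and further counterexamples were found by McKee and Yatsyna \cite{my}. Thus extra eigenvalues may be unavoidable, however large the matrix is. On the positive side, the recent preprint \cite{quintic} shows that $f^4$ is the characteristic polynomial of an integer symmetric matrix for all but finitely many irreducible real-rooted monic quintics $f$, up to translation, and gives an analogous finiteness result for primitive fields of any fixed degree.

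How many extra eigenvalues are really needed? Our main result says that a single one always suffices.

\begin{theorem}\label{main}
Let $f\in\Z[x]$ be a monic polynomial of degree $n\ge1$ whose roots are all real (and not necessarily distinct). Then there is an integer $a$ such that $(x-a)f(x)$ is the characteristic polynomial of an integer symmetric matrix of order $n+1$. Moreover, the matrix can be chosen to have positive entries.
\end{theorem}

In particular, every totally real algebraic integer of degree $n$ is an eigenvalue of a multigraph with loops on $n+1$ vertices. The bound is attained in every degree greater than one.

\begin{theorem}\label{exact}
$s(n)=n+1$ for every $n\ge 2$.
\end{theorem}

We deduce Theorem \ref{main} from a statement about lattices. Let $K$ be a finite product of totally real number fields, and let $\cO$ be the product of their rings of integers. An \emph{ideal lattice} of $K$ is a full $\Z$-lattice in $K$ which is an $\cO$-module, equipped with a form $\Tr(\alpha xy)$, where $\alpha\in K$ is totally positive and $\Tr=\Tr_{K/\Q}$.

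\begin{theorem}\label{lattice}
Suppose that $\dim_\Q K=n\ge2$, and let $\Lambda$ be an odd positive definite unimodular lattice of rank $n+1$. Then there is a primitive vector $w\in\Lambda$ such that $\Lambda\cap w^\perp$ is isometric to an ideal lattice of $K$. Moreover, $w$ can be chosen outside any given finite union of hyperplanes of $\Lambda\otimes\Q$.
\end{theorem}

Scaled trace forms are the standard tool in this subject \cite{bender,estes,beg}. In Section 2 we use them to prove that \emph{some} odd unimodular lattice of rank $n+1$ has a section as in Theorem \ref{lattice}. The real difficulty is that there are very many such lattices when $n$ is large, whereas we need the particular lattice $\Z^{n+1}$. We overcome it in Section 3, by constructing curves of rational orthogonal matrices which preserve the desired property at all primes but one, and which generate a dense set at the remaining prime. The proofs of Theorems \ref{main}--\ref{lattice} are completed in Section 3.3.

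\section{Existence of admissible lattices}
\subsection{Preliminaries}
We write $[a_1,\ldots,a_m]$ for a diagonal quadratic form, and $c_\ell=\prod_{i<j}(a_i,a_j)_\ell$ for its Hasse invariant at the place $\ell$. Recall that nondegenerate forms over $\Q_\ell$ are classified by dimension, determinant and Hasse invariant, and that $\prod_{\ell\le\infty}c_\ell=1$ for a form over $\Q$; see \cite[Ch.~IV]{serre}. A lattice over $\Z$, $\Z[1/p]$ or $\Z_p$ is \emph{unimodular} if it equals its dual. A unimodular $\Z$-lattice is \emph{odd} if it contains a vector $y$ with $\ip yy$ odd. We put $L[1/p]=L\otimes\Z[1/p]$ and $L_p=L\otimes\Z_p$, and denote norms by $\Nm$.

The odd positive definite unimodular lattices of a given rank $m\ge3$ form a single spinor genus. Strong approximation therefore gives the following classical result.

\begin{lemma}\cite{kneser}, \cite[\S\S102--106]{omeara}\label{kn}
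Let $L$ and $\Lambda$ be odd positive definite unimodular lattices of the same rank $m\ge3$. Then $L[1/p]$ and $\Lambda[1/p]$ are isometric for every odd prime $p$.
\end{lemma}

At the prime $2$ we shall use the Weil index.

\begin{lemma}\cite{weil}, \cite[Appendix]{rao}\label{we}
Let $k$ be a finite extension of $\Q_2$, let $\psi$ be a nontrivial additive character of $k$, and let $q$ be a nondegenerate quadratic form over $k$. The Weil index $\gamma(\psi\circ q)\in\mathbb{C}^\times$ depends only on the function $\psi\circ q$, up to isomorphism of the underlying topological group, and is multiplicative in orthogonal sums. If $\gamma_\psi(d)$ denotes the index of $x\mapsto\psi(dx^2)$, then
\[
\frac{\gamma_\psi(d)\,\gamma_\psi(dbc)}{\gamma_\psi(db)\,\gamma_\psi(dc)}=(b,c)_k\qquad\text{for all } b,c,d\in k^\times ,
\]
where $(\cdot,\cdot)_k$ is the Hilbert symbol.
\end{lemma}

We also need a form of Dirichlet's theorem.

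\begin{lemma}\label{di}
Let $k$ be a number field with different $\mathfrak d$, and let $S$ be a finite set of rational primes. For each $\ell\in S$, let $\beta_\ell$ be a generator of the ideal $\mathfrak d^{-1}\otimes\Z_\ell$. Then for infinitely many primes $q$ there is a totally positive $\alpha\in k$ such that $\alpha\mathfrak d$ is a prime ideal of norm $q$ and $\alpha/\beta_\ell$ is a square in $k\otimes\Q_\ell$ for every $\ell\in S$.
\end{lemma}
\begin{proof}
By weak approximation, choose a totally positive $\beta\in k$ such that each $\beta/\beta_\ell$ is the square of a unit. Then $\beta\mathfrak d$ is prime to $S$. Consider the modulus consisting of the real places and a large power of $\prod_{\ell\in S}\ell$. Every ray class contains infinitely many primes of degree one \cite[Ch.~VII, \S13]{neukirch}. Those in the class of $\beta\mathfrak d$ have the form $\eta\beta\mathfrak d$, where $\eta$ is totally positive and is a square in $k\otimes\Q_\ell$ for each $\ell\in S$. Take $\alpha=\eta\beta$.
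\end{proof}

\subsection{Admissible lattices and symmetric matrices}
From now on, $K=K_1\times\cdots\times K_r$ is a product of totally real number fields, $\cO=\cO_1\times\cdots\times\cO_r$, and $n=\dim_\Q K\ge2$. For a totally positive $\alpha\in K$ and a positive integer $N$, let $W=W(\alpha,N)$ be the space $K\oplus\Q v$ with the positive definite form
\[
\ip{x+cv}{x'+c'v}=\Tr(\alpha xx')+Ncc'.
\]
For $\theta\in K$ and a scalar $a$, define
\[
A_{\theta,a}(x+cv)=\theta x+acv .
\]
This operator is self-adjoint. Its characteristic polynomial is $x-a$ times that of multiplication by $\theta$ on $K$.

\begin{definition}
Let $R=\Z$ or $\Z[1/p]$. A unimodular $R$-lattice $\Lambda$ of full rank in $W$ is \emph{admissible} if $\Lambda\cap K$ is an $\cO$-module.
\end{definition}

\begin{lemma}\label{glue}
Let $\Lambda$ be a unimodular $R$-lattice of full rank in $W$, and let $\theta\in\cO$. Then $\theta(\Lambda\cap K)\subseteq\Lambda\cap K$ if and only if $A_{\theta,a}\Lambda\subseteq\Lambda$ for some $a\in\Q$. In this case, the possible values of $a$ form a coset of $\ip ww R$ in $R$, where $w$ generates $\Lambda\cap\Q v$.
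\end{lemma}
\begin{proof}
The `if' part is clear. Conversely, suppose that $M=\Lambda\cap K$ is stable under $\theta$, and put $m=\ip ww$. As $w$ is primitive and $\Lambda$ is unimodular, there is $y\in\Lambda$ with $\ip yw=1$, and then $\Lambda=M\oplus Ry$. The symmetric form $\ip{A_{\theta,a}\,\cdot}{\cdot}$ takes values in $R$ on $M\times\Lambda$. Hence $A_{\theta,a}$ preserves $\Lambda$ if and only if
\[
\ip{A_{\theta,a}y}{y}=\ip{A_{\theta,0}y}{y}+\frac am
\]
belongs to $R$. Since $my-w\in M$ and $A_{\theta,0}w=0$, we have $m\ip{A_{\theta,0}y}{y}=\ip{\theta(my-w)}{y}\in R$. The lemma follows.
\end{proof}

Thus an admissible lattice isometric to $\Z^{n+1}$ represents each $\theta\in\cO$ by an integer symmetric matrix with one extra eigenvalue.

\begin{example}\label{ex3}
A symmetric matrix with characteristic polynomial $x^2-3$ has the form $\left(\begin{smallmatrix}b&c\\c&-b\end{smallmatrix}\right)$ with $b^2+c^2=3$, so it cannot be integral. On the other hand,
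\[
\begin{pmatrix}1&2&3\\2&3&1\\3&1&2\end{pmatrix}
\]
has characteristic polynomial $(x-6)(x^2-3)$. Here $w=(1,1,1)^\T$, and $\Z^3\cap w^\perp$ is an ideal lattice of $\Q(\sqrt3)$.
\end{example}

\subsection{An admissible lattice in the genus of $\Z^{n+1}$}
We begin with the prime $2$. For an invertible $\beta\in K\otimes\Q_2$, let $q_\beta$ be the form $\Tr(\beta x^2)$ on $K\otimes\Q_2$.

\begin{lemma}\label{two}
There is a generator $\beta$ of the inverse different of $K\otimes\Q_2$ such that $q_\beta\perp[\det q_\beta]$ has Hasse invariant $1$.
\end{lemma}
\begin{proof}
Write $K\otimes\Q_2=\prod_i k_i$ as a product of fields, and let $U$ be the unit group of its maximal order. Fix a generator $\beta$ of the inverse different, and put $d=\det q_\beta$. For $u\in U$, the form
\[
V_u=q_{\beta u}\perp[d\,\Nm(u)]
\]
has dimension $n+1$ and square determinant. If the lemma fails, then all the $V_u$ have Hasse invariant $-1$, and hence are isometric.

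Fix a nontrivial additive character $\psi$ of $\Q_2$, and put $\psi_i=\psi\circ\Tr_{k_i/\Q_2}$. By Lemma \ref{we}, the Weil index of $\psi\circ V_u$ is
\[
\gamma(u)=\gamma_\psi(d\,\Nm(u))\prod_i\gamma_{\psi_i}(\beta_iu_i).
\]
As $\gamma(u)$ does not depend on $u$, the same lemma gives
\begin{equation}\label{hilb}
1=\frac{\gamma(1)\gamma(uu')}{\gamma(u)\gamma(u')}=(\Nm(u),\Nm(u'))_2\prod_i(u_i,u'_i)_{k_i}\qquad(u,u'\in U).
\end{equation}
We regard both factors on the right as bilinear forms on the $\mathbb F_2$-space $U/U^2$. The first has rank at most one, since $(b,c)_2=(-1)^{(b-1)(c-1)/4}$ for $b,c\in\Z_2^\times$. For the second, recall that the Hilbert symbol is nondegenerate on $k_i^\times/k_i^{\times2}$, which has dimension $[k_i:\Q_2]+2$. The classes of units form a hyperplane, and restricting a bilinear form to a hyperplane lowers its rank by at most two. So the second form has rank at least $\sum_i[k_i:\Q_2]=n\ge2$. This contradicts \eqref{hilb}.
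\end{proof}

\begin{proposition}\label{genus}
There exist $\alpha$ and $N$ such that $W(\alpha,N)$ contains an admissible odd unimodular $\Z$-lattice $L$.
\end{proposition}
\begin{proof}
Let $\mathfrak d_j$ and $d_j$ be the different and the discriminant of $K_j$, and let $\beta=(\beta_1,\ldots,\beta_r)$ be as in Lemma \ref{two}. Using Lemma \ref{di}, we choose totally positive elements $\alpha_j\in K_j$ successively for $j=1,\ldots,r$, such that\\
(i) $\alpha_j\mathfrak d_j$ is a prime ideal of prime norm $p_j$, and $p_j\nmid 2d_1\cdots d_r\,p_1\cdots p_{j-1}$;\\
(ii) $\alpha_j/\beta_j$ is a square in $K_j\otimes\Q_2$.\\
A further condition on $\alpha_r$ will be imposed below.

With the form $\Tr(\alpha_jxy)$, the lattice $\cO_j$ is integral and has determinant $d_j\Nm(\alpha_j)=p_j$. Put $\alpha=(\alpha_1,\ldots,\alpha_r)$, $N=p_1\cdots p_r$ and $W=W(\alpha,N)$. Then $L'=\cO\perp\Z v$ is an integral lattice of determinant $N^2$.

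Over $\Z_{p_j}$, the lattice $\cO_j$ is the orthogonal sum of a unimodular lattice and $[p_ju_j]$, where $u_j$ is a unit whose choice involves only $\alpha_j$. Hence $L'_{p_j}$ is the orthogonal sum of a unimodular lattice and $[p_ju_j,N]$, and
\begin{equation}\label{hasse}
c_{p_j}(W)=(p_ju_j,N)_{p_j}=\left(\frac{-u_jN/p_j}{p_j}\right).
\end{equation}
For $j<r$, the prime $p_j$ is unramified in $K_r$, so the norm maps the units of $\cO_r\otimes\Z_{p_j}$ onto $\Z_{p_j}^\times$. Since $p_r=d_r\Nm(\alpha_r)$, Lemma \ref{di} allows us to prescribe the Legendre symbol of $p_r$ modulo each of $p_1,\ldots,p_{r-1}$ when we choose $\alpha_r$. We do this so that $c_{p_j}(W)=1$ for all $j<r$. We also have $c_2(W)=1$ by (ii) and Lemma \ref{two}, and clearly $c_\ell(W)=1$ for $\ell=\infty$ and for odd $\ell\nmid N$. The product formula now gives $c_{p_r}(W)=1$.

By \eqref{hasse}, for every $j$ there is a unit $b_j\in\Z_{p_j}$ with $p_ju_j+b_j^2N=0$. Let $y_j$ be the basis vector of the summand $[p_ju_j]$. Then $(y_j+b_jv)/p_j$ is isotropic and has integral inner products with $L'_{p_j}$. Adjoining it gives an integral overlattice of $L'_{p_j}$ of index $p_j$, which is unimodular. Doing this for all $j$, we obtain a unimodular $\Z$-lattice $L\supseteq L'$. It is odd because $\ip vv=N$ is odd. Finally, $L\cap K$ is an integral lattice containing $\cO$, and $\cO$ has square-free determinant $N$. Thus $L\cap K=\cO$, and $L$ is admissible.
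\end{proof}

\section{Finding an admissible copy of a given lattice}
Fix $W=W(\alpha,N)$ and $L$ as in Proposition \ref{genus}. Let $\sigma_1,\ldots,\sigma_n$ be the $\Q$-algebra homomorphisms $K\to\mathbb R$. Let $F\subset\mathbb C$ be the Galois extension of $\Q$ generated by $\sqrt{-1}$, $\sqrt N$, and all the $\sigma_j(K)$ and $\sqrt{\sigma_j(\alpha)}$. Choose an odd prime $p$ which splits completely in $F$, fix an embedding $F\subset\Q_p$, and write $W_p=W\otimes\Q_p$. The aim of Sections 3.1 and 3.2 is to prove the following.

\begin{proposition}\label{dense}
Let $\Lambda$ be an admissible $\Z[1/p]$-lattice in $W$. Then the set of all $Q\in\SO(W)$ such that $Q\Lambda$ is admissible is dense in $\SO(W_p)$.
\end{proposition}

\subsection{Curves of rational orthogonal matrices}
Let $e_1,\ldots,e_n$ be the primitive idempotents of $K\otimes F$, numbered so that $\theta e_j=\sigma_j(\theta)e_j$ for $\theta\in K$. The vectors
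\[
x_0=v/\sqrt N,\qquad x_j=e_j/\sqrt{\sigma_j(\alpha)}\quad(1\le j\le n)
\]
form an orthonormal basis of $W\otimes F$, and hence of $W_p$. Matrices will be written in this basis, so that adjoints are transposes.

Let $E=K[\omega]$ be the quadratic algebra defined by $\omega^2=-\alpha/N$. There are $2n$ homomorphisms $\tau\colon E\to F$. They come in complex conjugate pairs $\{\tau,\bar\tau\}$, one pair extending each $\sigma_j$. If $\tau$ extends $\sigma_j$, we put
\[
z_\tau=e_j+\tau(\omega)v .
\]
Then $z_\tau,z_{\bar\tau}$ form a basis of the plane spanned by $x_0$ and $x_j$, and
\begin{equation}\label{iso}
\ip{z_\tau}{z_\tau}=0,\qquad\ip{z_\tau}{z_{\bar\tau}}=2\sigma_j(\alpha).
\end{equation}
Note also that $\phi(z_\tau)=z_{\phi\tau}$ for every $\phi\in\textup{Gal}(F/\Q)$.

The map $\xi\mapsto(\tau(\xi))_\tau$ identifies $E\otimes\Q_p$ with $\Q_p^{2n}$, so we regard $E$ as a dense subset of $\Q_p^{2n}$. For $\xi=(\xi_\tau)\in\Q_p^{2n}$ with distinct coordinates, let $\Gamma=\Gamma(\xi)$ be the skew-symmetric matrix of order $2n$ given by
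\[
\Gamma_{\tau\rho}=\frac{\ip{z_\tau}{z_\rho}}{\xi_\rho-\xi_\tau}\quad(\tau\ne\rho),\qquad\Gamma_{\tau\tau}=0 .
\]

\begin{definition}
We call $\xi\in\Q_p^{2n}$ \emph{generic} if its coordinates are distinct and different from $0$ and $1$, and $\Gamma(\xi)$ is invertible. For generic $\xi$ and an indeterminate $t$, define
\begin{equation}\label{curve}
Q_\xi(t)\,y=y+\sum_{\tau,\rho}\frac{t}{1-t\xi_\tau}\,(\Gamma^{-1})_{\tau\rho}\,\ip{z_\rho}{y}\,z_\tau .
\end{equation}
\end{definition}

The idea behind \eqref{curve} is to carry out Kneser's neighbor construction \cite{kneser} over $\Q[t]$, along the isotropic vectors $z_\tau$. By Harder's theorem (see \cite[Ch.~VII]{lam}) the resulting lattice is again constant, and $Q_\xi(t)$ is an explicit isometry. Formulas of this shape are standard for rational matrix functions with prescribed poles \cite{bgr}. We shall verify directly everything that we need.

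\begin{lemma}\label{orth}
Let $\xi$ be generic. Then $Q_\xi(t)$ is orthogonal of determinant $1$, and $Q_\xi(0)=I$. Its only possible poles are simple poles at the points $1/\xi_\tau$, and the residue at $1/\xi_\tau$ has image in the line spanned by $z_\tau$. If $\xi\in E$, then $Q_\xi(t)$ is an operator on $W\otimes\Q(t)$ with no pole in $\Q$.
\end{lemma}
\begin{proof}
Let $Z$ be the matrix with columns $z_\tau$, let $\Xi=\diag(\xi_\tau)$, and let $\Delta=(t^{-1}I-\Xi)^{-1}$. Then $Q=Q_\xi(t)$ satisfies
\[
Q=I+Z\Delta\Gamma^{-1}Z^\T,\qquad Q^\T=I-Z\Gamma^{-1}\Delta Z^\T .
\]
By the definition of $\Gamma$ and the isotropy of the $z_\tau$, we have
\[
Z^\T Z=\Gamma\Xi-\Xi\Gamma=\Delta^{-1}\Gamma-\Gamma\Delta^{-1},
\]
and so $\Delta Z^\T Z\Delta=\Gamma\Delta-\Delta\Gamma$. Therefore
\[
Q^\T Q-I=Z\left(\Delta\Gamma^{-1}-\Gamma^{-1}\Delta-\Gamma^{-1}(\Gamma\Delta-\Delta\Gamma)\Gamma^{-1}\right)Z^\T=0 .
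\]
The statements on $Q_\xi(0)$ and on the poles are evident from \eqref{curve}. The determinant is the constant $\pm1$, and it equals $1$ at $t=0$.

If $\xi\in E$, then $\textup{Gal}(F/\Q)$ merely permutes the terms of \eqref{curve}, so $Q_\xi(t)$ is defined over $\Q$. Since $\tau(\xi)$ differs from its complex conjugate $\bar\tau(\xi)$, none of the poles is rational.
\end{proof}

The next lemma is the key step. Although the values of $Q_\xi(t)$ have denominators divisible by many new primes, admissibility is not lost at any of them.

\begin{lemma}\label{key}
Let $\xi\in E$ be generic, and let $\Lambda$ be an admissible $\Z[1/p]$-lattice. Then there is a positive integer $D$ such that $Q_\xi(t)\Lambda$ is admissible for every $t\in D\,\Z[1/p]$.
\end{lemma}
\begin{proof}
Write $Q=Q_\xi$, and fix $\theta\in\cO$. By Lemma \ref{glue}, there is $a_0\in\Q$ with $A_{\theta,a_0}\Lambda\subseteq\Lambda$. Let $a(t)$ be the unique polynomial of degree at most $4n$ satisfying
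\[
a(0)=a_0,\qquad a(t)\equiv\tau(\theta)\pmod{(t-1/\xi_\tau)^2}\quad\text{for all }\tau .
\]
These conditions are permuted by $\textup{Gal}(F/\Q)$, so $a(t)\in\Q[t]$. We claim that
\[
B(t)=Q(t)^{-1}A_{\theta,a(t)}\,Q(t)=Q(t)^\T A_{\theta,a(t)}\,Q(t)
\]
is a polynomial in $t$.

It suffices to show that $B$ has no pole at $t_0=1/\xi_\tau$, for each $\tau$. Let $P$ be the orthogonal projection onto the line of $v$, and write
\[
A_{\theta,a(t)}=\tau(\theta)I+S+\bigl(a(t)-\tau(\theta)\bigr)P,\qquad S=A_{\theta,\tau(\theta)}-\tau(\theta)I .
\]
The symmetric matrix $S$ annihilates $v$ and $e_j$, where $\tau$ extends $\sigma_j$. Hence $Sz_\tau=0$. By Lemma \ref{orth}, we have $Q(t)=C/(t-t_0)+Y(t)$, where $Y$ is regular at $t_0$ and the image of $C$ lies in the line of $z_\tau$. Thus $SC=0$ and $C^\T S=0$, and we obtain
\[
B(t)=\tau(\theta)I+Y(t)^\T S\,Y(t)+\bigl(a(t)-\tau(\theta)\bigr)Q(t)^\T P\,Q(t).
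\]
In the last term, $Q^\T PQ$ has a pole of order at most two at $t_0$, while $a(t)-\tau(\theta)$ vanishes there to order at least two. This proves the claim.

We can now write $B(t)=A_{\theta,a_0}+\sum_{k\ge1}t^kB_k$, a finite sum in which the $B_k$ are operators on the rational space $W$. Choose a positive integer $D$ such that $DB_k\Lambda\subseteq\Lambda$ for all $k$ and for all $\theta$ in a fixed $\Z$-basis of $\cO$. If $t\in D\,\Z[1/p]$, then $B(t)$ preserves $\Lambda$. Equivalently, $A_{\theta,a(t)}$ preserves the unimodular lattice $Q(t)\Lambda$. So $Q(t)\Lambda\cap K$ is stable under every element of the basis, and $Q(t)\Lambda$ is admissible.
\end{proof}

\subsection{Density in the $p$-adic orthogonal group}
For $1\le j\le n$, let $T_j\subset\SO(W_p)$ be the group of rotations of the plane spanned by $x_0$ and $x_j$, acting trivially on its orthogonal complement. If $\tau$ extends $\sigma_j$, then by \eqref{iso} the elements of $T_j$ are given by $z_\tau\mapsto\lambda z_\tau$ and $z_{\bar\tau}\mapsto\lambda^{-1}z_{\bar\tau}$, with $\lambda\in\Q_p^\times$.

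\begin{lemma}\label{approx}
Every element of $T_j$ lies in the closure of
\[
\{Q_\xi(1)\colon\xi\in E\text{ is generic}\}.
\]
\end{lemma}
\begin{proof}
The generic points form an open subset of $\Q_p^{2n}$ on which $Q_\xi(1)$ is continuous. As $E$ is dense, we may allow $\xi$ to be any generic point of $\Q_p^{2n}$. We may also assume that the given element has parameter $\lambda\ne1$.

Choose $\xi_\tau,\xi_{\bar\tau}\notin\{0,1\}$ with $(1-\xi_{\bar\tau})/(1-\xi_\tau)=\lambda$. For each $k\ne j$, let $\{\rho,\bar\rho\}$ be the pair extending $\sigma_k$, and put $\xi_\rho=\mu_k$ and $\xi_{\bar\rho}=\mu_k+\delta$. Here the $\mu_k$ are fixed distinct numbers outside $\{0,1,\xi_\tau,\xi_{\bar\tau}\}$, and $\delta\ne0$ tends to $0$ in $\Q_p$. Listing $\tau,\bar\tau$ first and using \eqref{iso}, we have
\[
\Gamma=\begin{pmatrix}\Gamma_0&O(1)\\O(1)&\delta^{-1}\Gamma_1+O(1)\end{pmatrix},\qquad
\Gamma_0=\frac{2\sigma_j(\alpha)}{\xi_{\bar\tau}-\xi_\tau}\begin{pmatrix}0&1\\-1&0\end{pmatrix},
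\]
where $\Gamma_1$ is block diagonal with blocks $2\sigma_k(\alpha)\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Thus $\diag(I_2,\delta I)\,\Gamma$ tends to an invertible block upper triangular matrix. It follows that $\xi$ is generic for small $\delta$, and that $\Gamma^{-1}\to\diag(\Gamma_0^{-1},0)$.

By \eqref{curve}, $Q_\xi(1)$ tends to an operator which is the identity on the orthogonal complement of $z_\tau$ and $z_{\bar\tau}$, and which sends $z_\tau$ to
\[
z_\tau+\frac{(\Gamma_0^{-1})_{\tau\bar\tau}\ip{z_{\bar\tau}}{z_\tau}}{1-\xi_\tau}\,z_\tau=\left(1+\frac{\xi_\tau-\xi_{\bar\tau}}{1-\xi_\tau}\right)z_\tau=\lambda z_\tau .
\]
Similarly, it sends $z_{\bar\tau}$ to $\lambda^{-1}z_{\bar\tau}$.
\end{proof}

\begin{lemma}\label{gen}
The groups $T_1,\ldots,T_n$ generate $\SO(W_p)$.
\end{lemma}
\begin{proof}
Let $V_m$ be the span of $x_0,\ldots,x_m$ over $\Q_p$, and let $G_m$ be the group generated by $T_1,\ldots,T_m$. We prove by induction that $G_m=\SO(V_m)$, the case $m=1$ being trivial.

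Let $m\ge2$, and let $y=\sum_{j=0}^m y_jx_j$ satisfy $\ip yy=1$. We claim that $G_m$ can move $y$ into $V_{m-1}$. If $y_0^2+y_m^2$ is a nonzero square, then a rotation in $T_m$ does this. This covers $y=\pm x_m$. For any other $y$, we have $(y_0,y_j)\ne(0,0)$ for some $1\le j<m$. The group $T_j$ multiplies $y_0+\sqrt{-1}\,y_j$ and $y_0-\sqrt{-1}\,y_j$ by $\lambda$ and $\lambda^{-1}$, and these two numbers are not both zero. Hence we can make $|y_0|_p$ arbitrarily large without changing $y_m$. Then $y_0^2+y_m^2=y_0^2(1+y_m^2/y_0^2)$ is a nonzero square, and the claim follows.

By induction and Witt's theorem, $G_{m-1}$ is transitive on the unit vectors of $V_{m-1}$. So $G_m$ is transitive on the unit vectors of $V_m$. As it also contains the stabilizer $\SO(V_{m-1})$ of $x_m$, it equals $\SO(V_m)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Let $H$ be the set of all $g\in\SO(W_p)$ with the following property: for \emph{every} admissible $\Z[1/p]$-lattice $\Lambda$, there are elements $Q\in\SO(W)$ arbitrarily close to $g$ such that $Q\Lambda$ is admissible.

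The set $H$ is closed under multiplication. Indeed, given $g,g'\in H$ and $\Lambda$, first choose $Q'$ close to $g'$ with $Q'\Lambda$ admissible, and then choose $Q$ close to $g$ with $Q(Q'\Lambda)$ admissible.

Next, let $g\in T_j$ and let $\Lambda$ be admissible. By Lemma \ref{approx}, we can choose a generic $\xi\in E$ with $Q_\xi(1)$ close to $g$. Let $D$ be as in Lemma \ref{key}. Since $D\,\Z[1/p]$ is dense in $\Q_p$, it contains elements $t$ arbitrarily close to $1$. For such $t$, the element $Q_\xi(t)\in\SO(W)$ is close to $g$, and $Q_\xi(t)\Lambda$ is admissible. Thus $H$ contains each group $T_j$, and $H=\SO(W_p)$ by Lemma \ref{gen}.
\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{lattice}]
By Lemma \ref{kn}, we may regard $\Lambda$ as a lattice in $W$ with $\Lambda[1/p]=L[1/p]$. In particular, $\Lambda[1/p]$ is admissible. As $p$ is odd, the unimodular $\Z_p$-lattices $\Lambda_p$ and $L_p$ in $W_p$ are isometric. Moreover, $L_p$ has an orthogonal basis and so is preserved by a reflection. Hence
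\[
\Omega=\{g\in\SO(W_p)\colon g\Lambda_p=L_p\}
\]
is a nonempty open subset of $\SO(W_p)$.

Let the hyperplanes to be avoided be $y_1^\perp,\ldots,y_k^\perp$, where the $y_i\in W$ are nonzero. Each function $g\mapsto\ip{v}{gy_i}$ is a nonzero regular function on the algebraic group $\SO(W)$, because some real rotation carries $y_i$ to a multiple of $v$. This group is smooth and geometrically irreducible, so its nonempty $p$-adic open subsets are Zariski dense. Therefore
\[
\Omega'=\{g\in\Omega\colon\ip v{gy_i}\ne0\text{ for all }i\}
\]
is also nonempty and open.

By Proposition \ref{dense}, there is $Q\in\SO(W)\cap\Omega'$ such that $Q\Lambda[1/p]$ is admissible. Since $Q\Lambda_p=L_p$, we have
\[
Q\Lambda\cap K=\bigl(Q\Lambda[1/p]\cap K\bigr)\cap(L\cap K)_p .
\]
Both terms on the right are stable under $\cO$, so the $\Z$-lattice $Q\Lambda$ is admissible. Let $w$ generate $\Lambda\cap\Q\,Q^{-1}v$. Then $Q$ maps $\Lambda\cap w^\perp$ isometrically onto the ideal lattice $Q\Lambda\cap K$, and $\ip w{y_i}\ne0$ for all $i$.
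\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $f=x-c$, take $\left(\begin{smallmatrix}c+k&k\\k&c+k\end{smallmatrix}\right)$ with $k$ large. Now let $n\ge2$, and factor $f=f_1\cdots f_r$ into monic irreducible polynomials, with repetitions allowed. Put $K_j=\Q[x]/(f_j)$, and let $\theta\in\cO$ be the element whose $j$-th component is the class of $x$. Multiplication by $\theta$ on $K$ has characteristic polynomial $f$.

Apply the preceding proof to $\Lambda=\Z^{n+1}$ and the coordinate hyperplanes. We obtain an admissible $\Z$-lattice $\Lambda'\subset W$ with an orthonormal basis, in which a generator $w$ of $\Lambda'\cap\Q v$ has no zero coordinate. After changing the signs of some basis vectors, all coordinates of $w$ are positive. By Lemma \ref{glue}, there is an integer $a$ such that $A_{\theta,a}$ preserves $\Lambda'$. Its matrix $A$ in this basis is integral and symmetric, with characteristic polynomial $(x-a)f(x)$. Finally, for $k\in\Z$ the matrix of $A_{\theta,\,a+k\ip ww}$ is $A+kww^\T$, which has positive entries when $k$ is large.
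\end{proof}

Numbers $\theta$ with $s(\theta)>\deg\theta$ are already known from \cite{dobrowolski,my}. To cover every degree, we use a simple family of examples together with van der Blij's lemma \cite{blij}. It states that if $S$ is an integer symmetric matrix of determinant $\pm1$, and $u$ is an integer vector with $u^\T Sy\equiv y^\T Sy\pmod2$ for all integer vectors $y$, then the signature of $S$ is congruent to $u^\T Su$ modulo $8$. Such a vector $u$ always exists.

\begin{proof}[Proof of Theorem \ref{exact}]
Theorem \ref{main} gives $s(n)\le n+1$, and Example \ref{ex3} gives $s(2)\ge3$. For $n\ge3$, let
\[
f(x)=\prod_{j=0}^{n-1}(x-8j)-1 .
\]
This polynomial is irreducible by a classical argument of Schur: if $f=f_1f_2$ with monic nonconstant $f_1,f_2\in\Z[x]$, then $f_1+f_2$ is a nonzero polynomial of degree less than $n$ which vanishes at the $n$ points $8j$. The values of $f$ at $-4,4,12,\ldots,8n-4$ alternate in sign, so $f$ has exactly one root in each of the $n$ intervals $(8j-4,8j+4)$. Put $b=8(n-3)$. Then $f(b)=f(b+8)=-1$ and $f(b+4)>0$. Hence $f$ has exactly two roots in $(b,b+8)$.

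Suppose that a root of $f$ is an eigenvalue of an integer symmetric matrix $A$ of order at most $n$. Then $f$ is the characteristic polynomial of $A$. The matrices $S=A-bI$ and $S'=S-8I$ have determinant $\pm1$, and their signatures differ by $4$. But $S\equiv S'\pmod8$, so van der Blij's lemma, applied to both with the same vector $u$, shows that their signatures are congruent modulo $8$. This contradiction proves that $s(n)\ge n+1$.
\end{proof}

\section{A conjecture}
We have determined the order of the smallest matrix in the worst case, but we have not estimated the extra eigenvalue $a$, which is governed by the norm $\ip ww$ of its eigenvector. When $K$ is a field, Proposition \ref{genus} produces a vector of prime norm in some lattice of the genus. The passage to a prescribed lattice in Section 3 multiplies this norm by a rational square, over which we have no control. We expect that this loss can be avoided.

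\begin{conjecture}\label{prime}
Let $K$ be a totally real number field of degree $n\ge2$, and let $\Lambda$ be an odd positive definite unimodular lattice of rank $n+1$. Then there are infinitely many $w\in\Lambda$ such that $\ip ww$ is prime and $\Lambda\cap w^\perp$ is isometric to an ideal lattice of $K$.
\end{conjecture}

For $n\le7$, the only possible $\Lambda$ is $\Z^{n+1}$, and Conjecture \ref{prime} follows from the proof of Proposition \ref{genus}. For general $n$, that proof shows that the conclusion holds for at least one $\Lambda$, since there are only finitely many of them.

\end{document}
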